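\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bchi}{\overline{\chi}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[A sub-Burgess bound for twists of $GL(2)$ $L$-functions]{A sub-Burgess bound for $p$-power and factorable twists of $GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic or Maass Hecke cusp form for $SL(2,\Z)$, and let $\chi$ be a primitive character of odd modulus $q$. We prove two bounds.
\begin{enumerate}
\item If $q=p^r$, then $L(f\otimes\chi,\frac12)\ll_{f,\eps}q^{1/3+\eps}p^{\delta}$ uniformly in $p$ and $r$, where $\delta=0,\frac1{24},\frac1{48}$ for $r\equiv0,1,2\pmod 3$ respectively.
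\item If no prime factor of $q$ exceeds $q^{3/4}$, then $L(f\otimes\chi,\frac12)\ll_{f,\eps}q^{11/32+\eps}$.
\end{enumerate}
In particular, the Burgess exponent $3/8$ is lowered to $11/32$ for the square of a prime and for a product of two primes of comparable size.
\end{abstract}
\maketitle

\section{Introduction}

Fix a Hecke cusp form $f$ for $SL(2,\Z)$, holomorphic or Maass, with normalised Hecke eigenvalues $\lambda_f(n)$. For a primitive character $\chi$ modulo $q$, the series
\[
L(f\otimes\chi,s)=\sum_{n\ge1}\frac{\lambda_f(n)\chi(n)}{n^s}\qquad(\Re s>1)
\]
continues to an entire $L$-function of conductor $q^2$. We study its size at $s=1/2$ as $q$ grows. Convexity gives $q^{1/2+\eps}$. The two standard benchmarks below this are the Burgess exponent $3/8$ and the Weyl exponent $1/3$. Our first result concerns prime powers.

\begin{theorem}\label{t1}
Let $\chi$ be a primitive character modulo $q=p^r$, where $p$ is an odd prime. For every $\eps>0$,
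\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{\eps}\,p^{(5r+\lceil r/3\rceil)/16}.
\]
\end{theorem}

\begin{corollary}\label{c1}
If $\chi$ is primitive modulo $q=p^2$, then $L(f\otimes\chi,\frac12)\ll_{f,\eps}q^{11/32+\eps}$.
\end{corollary}

With one further input from algebraic geometry, the argument applies to every odd modulus.

\begin{theorem}\label{t2}
Let $q=q_1q_2$ be odd, and suppose that every prime whose square divides $q$ is a factor of $q_1$. For every primitive character $\chi$ modulo $q$,
\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{\eps}\left(q^{1/4}q_2^{1/8}+q^{3/8}q_2^{-1/16}\right).
\]
\end{theorem}

\begin{corollary}\label{c2}
If $q$ is odd and has no prime factor larger than $q^{3/4}$, then $L(f\otimes\chi,\frac12)\ll_{f,\eps}q^{11/32+\eps}$ for every primitive $\chi$ modulo $q$.
\end{corollary}

Corollary \ref{c2} covers all odd square-full moduli, and a proportion $1-\log(4/3)>0.71$ of all odd moduli.

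We now review earlier work. The first subconvex bound in this problem, with exponent $5/11$, is due to Duke, Friedlander and Iwaniec \cite{DFI}. The Burgess exponent was reached by Bykovski\u{\i} \cite{By} for holomorphic forms and by Blomer and Harcos \cite{BH} in general. Other proofs appear in \cite{AHLS,Y}. Conrey and Iwaniec \cite{CI} obtained the Weyl exponent for quadratic $\chi$. Petrow and Young \cite{PY} extended their method to all Dirichlet $L$-functions, but it rests on non-negativity of central values and does not cover a fixed cusp form twisted by a general character. In the $t$-aspect, Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} have gone below the Weyl exponent.

For $q=p^r$, Blomer and Mili\'cevi\'c \cite{BM} proved the bound $p^{7/6}q^{1/3+\eps}$; see \cite{GLQ} for a hybrid bound with $p$ fixed. The dependence on $p$ was sharpened as follows.

\begin{theorem}[Munshi and Singh {\cite[Theorem 1.1]{MS}}]\label{tMS}
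For $\chi$ primitive modulo $q=p^r$,
\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{\eps}p^{(r-\lfloor r/3\rfloor)/2}.
\]
\end{theorem}

Both this bound and ours have the shape $q^{1/3+\eps}p^\delta$, with the following values of $\delta$.
\[
\begin{array}{c|ccc}
r\bmod 3&0&1&2\\ \hline
\text{Theorem \ref{tMS}}&0&1/6&1/3\\
\text{Theorem \ref{t1}}&0&1/24&1/48
\end{array}
\]
Theorem \ref{tMS} does not improve on the Burgess bound when $r=2,4,5,8$, and for $r=2$ it is the convexity bound. Theorem \ref{t1} improves on the Burgess bound for every $r\ge2$. Munshi and Singh also treat a product of two primes of size about $q^{1/2}$, where they recover the exponent $3/8$. For two factors of sizes $q^{1/3}$ and $q^{2/3}$, Weyl strength was reached by Lin and Michel \cite{LM}. The main new case is thus the balanced one, $q_1\approx q_2$, for which we know of no exponent below $3/8$ in the literature for general $\chi$.

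The natural goal is the Weyl bound for every modulus, and we do not reach it. Our exponent for $q=p^2$ exceeds $1/3$ by $1/96$, and for prime $q$ we only recover the Burgess bound.

Several ingredients of the proof are borrowed. The starting point is the amplified second moment at level $q$ of \cite{By,BH,FKM}, in a geometric form close to that of Yang \cite{Y}. Lowering the conductor by a congruence modulo a divisor of $q$ goes back to the $q$-analogue of van der Corput's method \cite{HB}, and it is also the basis of \cite{MS}. Trilinear sums are estimated through the norm of a differenced kernel in work on nonlinear Roth theorems \cite{BC,DLS,Le}. The outcome resembles the fourth moment and triple product arguments of \cite{JM,BJN,Kh}. The new point is to use a product of two amplifiers and to keep one of them inside Cauchy's inequality on the geometric side. This pays for a congruence to a modulus larger than $q^{1/3}$.

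\section{Sketch of the proof}

In this section $q=p^2$ and $q_1=q_2=p$. We ignore factors $q^\eps$ and degenerate terms.

\smallskip
{\bf Step 1. Amplification.} View $f$ as a form of level $q$, and use an amplifier of length $L$. This gives
\[
|L(f\otimes\chi,\tfrac12)|^2\ll q/L+q^{1/2}L\,|\mathcal E|,\qquad
\mathcal E=\frac1{K^2}\sum_{k+k'=\ell}\alpha(\ell)\beta(k)\gamma(k')F(k/\ell).
\]
All variables have size $K=L^2$. The sequence $\alpha$ comes from the amplifier, $\beta$ and $\gamma$ are divisor-like, and $F$ is a bounded function modulo $q$. The trivial estimate $\mathcal E\ll1$ gives the Burgess bound.

\smallskip
{\bf Step 2. Evaluating the character sum.} We find that $F(x)=\sum_{\rho^2=x}\chi(1+\rho)^2$. If two values of $\rho$ agree modulo $p$, the quotient of the corresponding terms is a $p$-th root of unity.

\smallskip
{\bf Step 3. Cauchy's inequality.} Since the amplifier is a product, we have $\ell=nm$ with $n\asymp N$, $m\asymp M$ and $NM=K$. We place $m$ and $\rho\bmod p$ outside the absolute value, and keep $n$ and $k$ inside. The inner sum has $NK/p$ terms, so the diagonal contributes $p/(NK)$ to $|\mathcal E|^2$. With $N=1$ this term would prevent any gain over the Burgess bound.

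\smallskip
{\bf Step 4. A bilinear estimate.} The off-diagonal splits into bilinear forms of size $M\times M$. Their kernels have period $p$ and operator norm $O(p^{1/2})$. For $M=p$ they contribute $p^{-1/2}$ to $|\mathcal E|^2$. The choice $N=p^{1/4}$ gives $L=p^{5/8}$ and $\mathcal E\ll p^{-1/4}$, whence $|L(f\otimes\chi,\frac12)|^2\ll p^{11/8}$.

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$ and $e_p(x)=e(x/p)$, and $\tau_\chi$ for the Gauss sum. The symbol $\|\cdot\|$ is the $\ell^2$ or $L^2$ norm of a function and the operator norm of a matrix. Implied constants may depend on $f$ and $\eps$, except in statements about a single prime, where they are absolute. The value of $\eps$ may change from line to line, and we may assume that $q$ is large.

\subsection{Holomorphic and Maass cusp forms}
The Fourier expansion of $f(z)$, $z=x+iy$, is
\[
\sum_{n\ge1}\lambda_f(n)n^{(k_f-1)/2}e(nz)\qquad\text{or}\qquad
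\sqrt y\sum_{n\ne0}\lambda_f(n)K_{it_f}(2\pi|n|y)e(nx).
\]
In the Maass case the weight $k_f$ is $0$, $t_f$ is real, and $\lambda_f(-n)=\epsilon_f\lambda_f(n)$ with $\epsilon_f=\pm1$. The $\lambda_f(n)$ are real. Put $\mathbf n(x)=\sm1x01$ and $\mathbf a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. Let $\phi$ be the weight $k_f$ function on $SL(2,\Z)\backslash SL(2,\R)$ with $\phi(\mathbf n(x)\mathbf a(y))=y^{k_f/2}f(x+iy)$.

If $f$ is holomorphic, set $\varphi=\phi$ and $V(y)=y^{k_f/2}e^{-2\pi y}$. If $f$ is Maass and $\epsilon_f\chi(-1)=1$, set $\varphi=\phi$ and $V(y)=2y^{1/2}K_{it_f}(2\pi y)$. In the remaining case set $\varphi(g)=\frac{d}{dx}\phi(g\mathbf n(x))|_{x=0}$ and $V(y)=4\pi i\,y^{3/2}K_{it_f}(2\pi y)$. In all cases
\begin{equation}\label{period}
\sum_{u\bmod q}\bchi(u)\,\varphi\bigl(\mathbf n(u/q)\mathbf a(1/Y)\bigr)=\tau_{\bchi}\,S(Y),\qquad
S(Y)=\sum_{n\ge1}\frac{\lambda_f(n)\chi(n)}{\sqrt n}V\Bigl(\frac nY\Bigr).
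\end{equation}
There is a function $\kappa\in C_c^\infty(SL(2,\R))$, depending only on $f$ and $\chi(-1)$, with
\begin{equation}\label{repro}
\varphi(g)=\int_{SL(2,\R)}\phi(gh)\kappa(h)\,dh.
\end{equation}
For $\varphi=\phi$ this is a theorem of Harish-Chandra \cite[Theorem 2.14]{Bo}, and the other case follows by differentiation.

\begin{lemma}\label{reduce}
We have $L(f\otimes\chi,\frac12)\ll q^{1/4}+(\log q)\sup_{q^{1/2}\le Y\le q}|S(Y)|$.
\end{lemma}

\begin{proof}
Let $w=\sm01{-1}0$, so that $\varphi(gw)=\pm\varphi(g)$. For $u\bar u\equiv1\pmod q$ we have
\[
\mathbf n(u/q)\mathbf a(1/Y)\in SL(2,\Z)\,\mathbf n(-\bar u/q)\mathbf a(Y/q^2)\,w.
\]
Replacing $\chi$ by $\bchi$ does not change $|S(Y)|$, so \eqref{period} gives $|S(Y)|=|S(q^2/Y)|$. Thus $S$ decays rapidly at $0$ and $\infty$, and the identity
\[
\int_0^\infty S(Y)Y^{-s}\frac{dY}Y=L(f\otimes\chi,\tfrac12+s)\int_0^\infty V(y)y^s\frac{dy}y
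\]
continues to $s=0$. There the last integral is a non-zero multiple of a product of gamma values. The Rankin--Selberg bound $\sum_{n\le x}\lambda_f(n)^2\ll x$ gives $S(Y)\ll Y^{1/2}$, which disposes of $Y\le q^{1/2}$.
\end{proof}

\subsection{Hecke operators}
For $(\ell,q)=1$, let $\mathcal M_\ell$ be the set of integer matrices of determinant $\ell$ whose lower left entry is divisible by $q$. The operators
\[
T_\ell\Phi(g)=\ell^{-1/2}\sum_{\delta\in\Gamma_0(q)\backslash\mathcal M_\ell}\Phi(\ell^{-1/2}\delta g)
\]
are self-adjoint on $L^2(\Gamma_0(q)\backslash SL(2,\R))$. They satisfy $T_nT_m=\sum_{d\mid(n,m)}T_{nm/d^2}$ and $T_\ell\phi=\lambda_f(\ell)\phi$. In this space $\|\phi\|^2\ll q^{1+\eps}$.

Let $\varpi$ run over primes. We have $|\lambda_f(\varpi)|\le2\varpi^{7/64}$ by \cite{KS}, and $\sum_{\varpi\le x}\lambda_f(\varpi)^2\log\varpi\sim x$ by the prime number theorem for $f\times f$ (see \cite{LY}). Hence
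\begin{equation}\label{pnt}
\sum_{L<\varpi\le2L,\ \varpi\nmid q}\lambda_f(\varpi)^2\gg\frac L{\log L}\qquad(L\ge q^\eps).
\end{equation}

\subsection{Some lemmas}
The following facts are standard. Parts (b) and (c) are Postnikov's formula and Hensel's lemma.

\begin{lemma}\label{padic}
Let $p$ be odd and let $\chi$ be primitive modulo $p^r$.
\begin{enumerate}
\item[(a)] For $0\le i<r$, the sum of $\chi$ over any residue class modulo $p^i$ is zero.
\item[(b)] If $r\ge2$, there is a unit $B$ with $\chi(1+t)=e(B\log(1+t)/p^r)$ for all $t\in p\Z_p$.
\item[(c)] A series $\sum c_i(u-u_0)^i$ with $c_i\in\Z_p$ and $c_1\in\Z_p^\times$ maps $u_0+p\Z_p$ isometrically onto $c_0+p\Z_p$.
\end{enumerate}
\end{lemma}

The next lemma is needed only for Theorem \ref{t2}.

\begin{lemma}\label{katz}
Let $\chi$ be a non-trivial character modulo an odd prime $p$. Let $\mathbb E$ be $\F_p\times\F_p$ or $\F_{p^2}$, and let $\vartheta$ be a character of $\mathbb E^\times$. For $t\in\F_p^\times$ put
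\begin{align*}
\mathrm{Hyp}(t)&=\sum_{\substack{x_i,y_j\in\F_p^\times\\x_1x_2x_3x_4=ty_1y_2}}\chi^2(x_1)\bchi(y_1y_2)\,e_p(x_1+x_2+x_3+x_4-y_1-y_2),\\
\mathrm{Kl}(t)&=\sum_{z\in\mathbb E,\ \mathrm Nz=t}\vartheta(z)\,e_p(-\operatorname{Tr}z).
\end{align*}
Then $\sum_t\mathrm{Hyp}(t)\mathrm{Kl}(t)\ll p^{7/2}$.
\end{lemma}

\begin{proof}
The lists $(\chi^2,1,1,1)$ and $(\chi,\chi)$ are disjoint. By \cite[Theorem 8.4.2]{K2}, $-\mathrm{Hyp}$ is the trace function of a geometrically irreducible lisse sheaf on $\mathbb G_m$ of rank $4$, pure of weight $5$. By \cite[Theorem 4.1.1 and \S8.8]{K1}, $-\mathrm{Kl}$ is the trace function of a lisse sheaf on $\mathbb G_m$ of rank $2$, pure of weight $1$. Both sheaves are tame at $0$ and have Swan conductor $1$ at $\infty$. An irreducible sheaf of rank $4$ has no non-zero map to a sheaf of rank $2$, so $H^2_c$ of the tensor product vanishes. Its $H^1_c$ has bounded dimension by the Grothendieck--Ogg--Shafarevich formula, and weights at most $7$ by Deligne's theorem \cite{De}.
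\end{proof}

\section{Proof of Theorem \ref{t1}}

We work with any factorisation $q=q_1q_2$ as in Theorem \ref{t2}, and establish the following bound.

\begin{proposition}\label{prop}
For $q^{1/2}\le Y\le q$ we have
\[
|S(Y)|^2\ll q^\eps\bigl(q^{1/2}q_2^{1/4}+q^{3/4}q_2^{-1/8}\bigr).
\]
\end{proposition}

One local estimate, for primes that do not divide $q_1$, is postponed to Section \ref{s5}. It is not needed for Theorem \ref{t1}, where we take $q_1=p^{\lceil r/3\rceil}$.

\subsection{Application of the amplifier}
Let $q^\eps\le L_1,L_2\le q$ be such that the intervals $(L_i,2L_i]$ are disjoint. Let $A_i$ be the sum \eqref{pnt} with $L=L_i$. Summing over the same primes, put $\mathsf B_i=A_i^{-1}\sum_\varpi\lambda_f(\varpi)T_\varpi$. Then $\mathsf B_i\phi=\phi$ and
\begin{equation}\label{square}
\mathsf B_i^2=A_i^{-1}T_1+A_i^{-2}\sum_{\varpi,\varpi'}\lambda_f(\varpi)\lambda_f(\varpi')T_{\varpi\varpi'}.
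\end{equation}
Let $g_u=\mathbf n(u/q)\mathbf a(1/Y)$ and
\[
\mathcal P(g)=\sum_{u\bmod q}\chi(u)\sum_{\delta\in\Gamma_0(q)}\overline{\kappa(g_u^{-1}\delta g)}.
\]
Unfolding, with \eqref{period} and \eqref{repro}, gives $\tau_{\bchi}S(Y)=\langle\phi,\mathcal P\rangle=\langle\phi,\mathsf B_1\mathsf B_2\mathcal P\rangle$. By Cauchy's inequality,
\begin{equation}\label{bessel}
|S(Y)|^2\ll q^\eps\langle\mathsf B_1^2\mathsf B_2^2\mathcal P,\mathcal P\rangle.
\end{equation}
The function $\omega(g)=\int\overline{\kappa(gh)}\kappa(h)\,dh$ is smooth and compactly supported, and a second unfolding gives
\[
\ell^{1/2}\langle T_\ell\mathcal P,\mathcal P\rangle=\sum_{u,u'\bmod q}\bchi(u)\chi(u')\sum_{\delta\in\mathcal M_\ell}\omega(\ell^{-1/2}g_{u'}^{-1}\delta g_u).
\]
Put $\eta=q/Y\in[1,q^{1/2}]$. For $\delta=\sm{a_0}{b_0}{qc}{d_0}$ we compute $g_{u'}^{-1}\delta g_u=\sm a{b/\eta}{c\eta}d$, where
\[
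a=a_0-cu',\qquad d=d_0+cu,\qquad b=qb_0+au-u'(d-cu).
\]
So $(a,b,c,d)$ runs over the integer solutions of $ad-bc=\ell$ with $u'(d-cu)\equiv au-b\pmod q$. As $(\ell,q)=1$, this congruence forces $d-cu$ to be a unit. We sum over $u'$ and replace $u$ by $-u$ to obtain
\begin{equation}\label{geom}
\ell^{1/2}\langle T_\ell\mathcal P,\mathcal P\rangle=\mathcal O(\ell):=\sum_{ad-bc=\ell}\omega\Bigl(\ell^{-1/2}\sm a{b/\eta}{c\eta}d\Bigr)\mathcal C(a,b,c,d),
\end{equation}
where
\[
\mathcal C(a,b,c,d)=\sum_{u\bmod q}\chi(au+b)\bchi(cu+d)\bchi(u).
\]
By \eqref{square}, the inner product in \eqref{bessel} is a sum of four expressions
\begin{equation}\label{piece}
\Sigma=\sum_{n,m}\alpha_1(n)\alpha_2(m)\,\mathcal O(nm),
\end{equation}
one for each choice of $N\in\{1,L_1^2\}$ and $M\in\{1,L_2^2\}$. The sequences $\alpha_1$ and $\alpha_2$ are supported on integers coprime to $q$ in $[N,4N]$ and $[M,4M]$ respectively, and
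\begin{equation}\label{norms}
\|\alpha_1\|\ll q^\eps L_1^{-1}N^{-1/2},\qquad\|\alpha_2\|\ll q^\eps L_2^{-1}M^{-1/2}.
\end{equation}
We write $K=NM$.

\subsection{Evaluation of the character sum}
By the Chinese remainder theorem, $\mathcal C=\prod_{p\mid q}\mathcal C_p$. In this subsection $p^r\,\|\,q$, and $\chi$ denotes the component of the character modulo $p^r$. For $0\le\nu\le r$ and $x\in p^{2\nu}\Z_p$, put
\[
G_\nu(x)=\sideset{}{^*}\sum_{v\bmod p^r}\chi(1+p^\nu v)\,\chi\Bigl(1+\frac x{p^\nu v}\Bigr).
\]
This function has period $p^{r+\nu}$.

\begin{lemma}\label{eval}
Suppose that $p\nmid\ell=ad-bc$, and let $p^\nu=(b,c,p^r)$ and $x=-bc/\ell$.
\begin{enumerate}
\item[(i)] If $p\nmid d$, then $\mathcal C_p=\chi(\ell)\bchi(d)^2G_\nu(x)$. If $p\nmid a$, then $\mathcal C_p=\bchi(\ell)\chi(a)^2\overline{G_\nu(x)}$.
\item[(ii)] If $p\mid(a,d)$, then $\mathcal C_p=0$ for $r\ge2$, and $\mathcal C_p=\chi(b)\bchi(c)\sum_u\bchi(u)^2$ for $r=1$.
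\item[(iii)] On $p^{2\nu}\Z_p$ we have $|G_\nu|\le2p^{(r+\nu)/2}$. If $\nu\le r-2$, then
\begin{equation}\label{stat}
G_\nu(x)=p^{(r+\nu)/2}\sum_{\rho\in p^\nu\Z_p^\times,\ \rho^2=x}\zeta(\rho)\,\chi(1+\rho)^2,
\end{equation}
where $|\zeta(\rho)|=1$ and $\zeta(\rho)$ depends only on $\rho\bmod p^{\nu+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The case $\nu=r$ is immediate. Let $\nu<r$ and $p\nmid d$. We have
\[
\frac{au+b}{u(cu+d)}=\frac\ell{d^2}(1+t)(1+t'),\qquad t=\frac{-cu}{cu+d},\quad t'=\frac{b(cu+d)}{\ell u},\quad tt'=x.
\]
If $p^\nu\,\|\,c$, then $v=t/p^\nu$ runs over the units with $p\nmid1+p^\nu v$ as $u$ runs over the units with $p\nmid cu+d$. Otherwise $p\mid c$ and $p^\nu\,\|\,b$, and $v=t'/p^\nu$ runs over all units. This proves the first formula. The second follows from it, because $u\mapsto1/u$ shows that $\mathcal C_p(a,b,c,d)=\overline{\mathcal C_p(d,c,b,a)}$.

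(ii) The case $r=1$ is immediate. The logarithmic derivative of $(au+b)/(u(cu+d))$ is congruent to $-2/u$ modulo $p$. So for $r\ge2$ each class of $u$ modulo $p$ contributes zero, by Lemma \ref{padic}(a),(c).

(iii) Write $x=p^{2\nu}x_0$. The bound is trivial for $\nu=r$. For $\nu=r-1\ge1$, the sum equals $p^{r-1}\sum^*_{v\bmod p}e_p(B(v+x_0\bar v))$, and we use Weil's bound for Kloosterman sums. For $r=1$ and $\nu=0$, it equals $-1$ if $p\mid x$, and otherwise we use Weil's bound for multiplicative character sums. Both bounds are in \cite[Chapter 11]{IK}.

Now let $\nu\le r-2$. The summand is $\chi(1+x+p^\nu(v+x_0/v))$. By Lemma \ref{padic}(a),(c), a class of $v$ modulo $p$ contributes zero unless $v^2\equiv x_0$. Each remaining class contains a unique unit $\theta$ with $\theta^2=x_0$. Put $\rho=p^\nu\theta$. The class contributes zero if $p\mid1+\rho$. Otherwise substitute $\xi=(v-\theta)/((1+\rho)\sqrt{v\theta})$, where $\sqrt{v\theta}\equiv\theta\pmod p$. The contribution becomes
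\[
\chi(1+\rho)^2\sum_{\xi\bmod p^r,\ p\mid\xi}\chi(1+\rho\xi^2).
\]
The last sum is unchanged when $\rho$ is multiplied by the square of a unit, so it depends only on $\rho\bmod p^{\nu+1}$. Let $j=r-\nu$. Shifting $\xi$ by multiples of $p^{\lceil j/2\rceil}$ shows that only the terms with $p^{\lfloor j/2\rfloor}\mid\xi$ contribute. These terms equal $1$ if $j$ is even, and form a quadratic Gauss sum modulo $p$ if $j$ is odd. In both cases the sum has absolute value $p^{r-j/2}$. This proves \eqref{stat}, and the bound follows.
\end{proof}

\subsection{Reduction to a trilinear sum}
We first remove from \eqref{geom} the terms with $abcd=0$. If $c=0$, M\"obius inversion and the primitivity of $\chi$ show that $\mathcal C$ is $\chi(a)\bchi(d)$ times the Ramanujan sum $c_q(b)$. Thus $|\mathcal C|\le(b,q)$. In the same way $|\mathcal C|\le(c,q)$ if $b=0$. If $ad=0$, then $bc=-\ell$ is coprime to $q$, and Lemma \ref{eval} gives $\mathcal C\ll q^{1/2+\eps}(a,d,q)^{1/2}$. On the support of $\omega$ we have $a,c,d\ll K^{1/2}$ and $b\ll(qK)^{1/2}$. By the divisor bound, these terms contribute $\ll q^\eps(q+(qK)^{1/2})$ to $\mathcal O(\ell)$. By \eqref{norms}, their contribution to $\Sigma$ is
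\begin{equation}\label{degen}
\ll q^\eps\Bigl(\frac q{L_1L_2}+q^{1/2}\Bigr).
\end{equation}

Next we separate variables in the other terms. Choose $U\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,16]$. Then $\Omega(g)=U(\det g)\,\omega(g/\sqrt{\det g})$ is a fixed function in $C_c^\infty(\R^4)$, and the weight in \eqref{geom} is its value at $K^{-1/2}(a,b/\eta,c\eta,d)$. By Fourier inversion we may replace this weight, at bounded cost, by a function of $(a,d)$ times a function of $(b,c)$. These functions are bounded by $1$ and are supported on $0<|ad|\ll K$ and $0<|bc|\ll K$.

We now fix $D=(b,c,q)$. For each $p\mid q$ we also fix which of the three conditions
\[
p\nmid d,\qquad p\mid d\text{ and }p\nmid a,\qquad p\mid(a,d)
\]
holds. There are $O(q^\eps)$ choices. Let $E$ be the product of the primes of the third kind. We may assume that $(D,E)=1$ and, by Lemma \ref{eval}(ii), that $p\,\|\,q$ for $p\mid E$. Apply Lemma \ref{eval}, absorb the values of characters into the coefficients, and put $k=-bc$ and $k'=ad$. It remains to bound
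\begin{equation}\label{tri}
\mathcal T=\sum_{n,m}\alpha_1(n)\alpha_2(m)\sum_{k+k'=nm}\beta(k)\gamma(k')\prod_{p\mid q}F_p\Bigl(\frac k{nm}\Bigr).
\end{equation}
Here \eqref{norms} still holds, and $\beta,\gamma\ll q^\eps$ are supported on
\begin{equation}\label{supp}
0<|k|,|k'|\ll K,\qquad D^2\mid k,\qquad E^2\mid k'.
\end{equation}
For $p\mid E$, the function $F_p$ is the constant $p$. For the other primes it is $G_\nu$ or $\overline{G_\nu}$, where $p^\nu\,\|\,D$.

\subsection{Lowering the conductor}
Fix $p\mid q$, and let $p^r,p^{r_1},p^{r_2},p^\nu,p^\mu$ be the exact powers of $p$ dividing $q,q_1,q_2,D,DE$.

\begin{lemma}\label{local}
There are finitely many functions $H_\sigma$ on $\Z_p^2$ and $c_\sigma$ on $\Z_p^\times$, with $\sum_\sigma|c_\sigma(m)|^2\le1$, such that
\[
F_p(y/m)=p^{r/2}\sum_\sigma c_\sigma(m)H_\sigma(y,m)
\]
whenever $m\in\Z_p^\times$, $y\in D^2\Z_p$ and $m-y\in E^2\Z_p$. Moreover, the kernels
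\[
\mathcal K_{p,s}(y,y')=\sum_\sigma H_\sigma(y,y+y')\overline{H_\sigma(y+s,y+y')}\qquad(s\in\Z_p)
\]
have the following properties.
\begin{enumerate}
\item[(i)] $\mathcal K_{p,0}(y,y')\ll p^{r_1+\mu}$.
\item[(ii)] $\mathcal K_{p,s}$ has periods $P$ in $y$ and $P'$ in $y'$, both powers of $p$ and at least $p^{r_2}$, for which the resulting $P\times P'$ matrix has norm $\ll p^{r_2/2}(s,p^{2r})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case 1: $p\mid E$.} Here $r=\mu=1$. Let $\sigma$ run modulo $p^2$, and take $H_\sigma=p^{1/2}\mathbf 1_{y\equiv\sigma}$ and $c_\sigma(m)=\mathbf 1_{m\equiv\sigma}$. The kernel is the constant $p\,\mathbf 1_{p^2\mid s}$, and (i) and (ii) hold with $P=P'=p$.

In the other cases $\mu=\nu$. Replacing $\chi$ by $\bchi$ if necessary, we may assume that $F_p=G_\nu$.

\emph{Case 2: $\nu\ge r_2$.} Let $\sigma$ run modulo $p^{r+\nu}$, and take $H_\sigma=2p^{r/2}\mathbf 1_{y\equiv\sigma}$. Put $c_\sigma(m)=G_\nu(\sigma/m)/(2p^r)$ for the $p^{r-\nu}$ classes with $p^{2\nu}\mid\sigma$, and $c_\sigma=0$ otherwise. Lemma \ref{eval}(iii) gives $\sum|c_\sigma|^2\le1$. The kernel is the constant $4p^r\mathbf 1_{p^{r+\nu}\mid s}$, and (i) and (ii) hold with $P=P'=p^{r_2}$.

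\emph{Case 3: $\nu<r_2$ and $r_1=0$.} The hypothesis on $q_1$ forces $r=1$ and $\nu=0$. This case is proved in Section \ref{s5}.

\emph{Case 4: $\nu<r_2$ and $r_1\ge1$.} Now \eqref{stat} applies. Let $\sigma$ run over $p^\nu\Z_p^\times$ modulo $p^{\nu+r_1}$, and take $c_\sigma=p^{-r_1/2}\zeta(\sigma)$ and
\[
H_\sigma(y,m)=p^{(r_1+\nu)/2}\,\mathbf 1_{p\nmid m}\sum_{\rho^2=y/m,\ \rho\equiv\sigma\ (p^{\nu+r_1})}\chi(1+\rho)^2.
\]
Then (i) is clear. The kernel vanishes unless $p^{2\nu}\,\|\,y$ and $p^{2\nu+r_1}\mid s$, which we now assume. Define $j$ by $(s,p^{r+\nu})=p^{r+\nu-j}$, so that $0\le j\le r_2-\nu$. Write
\[
y=p^{2\nu}u,\qquad y'=v,\qquad m=p^{2\nu}u+v,\qquad\rho=p^\nu\theta.
\]
Then $\mathcal K_{p,s}(y,y')=p^{r_1+\nu}\mathcal W(u,v)$, where
\begin{equation}\label{W}
\mathcal W(u,v)=\sum_{\substack{\theta^2=u/m\\p\nmid um(1+\rho)}}\bchi\Bigl(1+\frac\rho{1+\rho}\bigl(\sqrt{1+s/y}-1\bigr)\Bigr)^2
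\end{equation}
and the square root is congruent to $1$ modulo $p$. This function is bounded by $2$ and has period $p^{\max(j,1)}$ in each variable.

Take $P=p^{r_2+\nu}$ and $P'=p^{r_2}$, so that $u$ runs modulo $p^{r_2-\nu}$ and $v$ modulo $p^{r_2}$. On these ranges the matrix $\mathcal W$ has norm $\ll p^{r_2-\nu/2-j}\cdot p^{j/2+\nu}$. This is trivial for $j=0$, and follows from Lemma \ref{norm} below for $j\ge1$. Therefore $\mathcal K_{p,s}$ has norm
\[
\ll p^{(\nu+j)/2}\,p^{r+\nu-j}\le p^{r_2/2}(s,p^{2r}).\qedhere
\]
\end{proof}

\begin{lemma}\label{norm}
For $j\ge1$, the $p^j\times p^j$ matrix \eqref{W} has norm $\ll p^{j/2+\nu}$.
\end{lemma}

\begin{proof}
Write $s=p^{2\nu+i}s_0$, where $i=r-\nu-j\ge1$ and $s_0$ is a unit. By Lemma \ref{padic}(b), the summand in \eqref{W} is $e(\Psi/p^j)$, where
\[
\Psi=-2Bp^{-\nu-i}\log\Bigl(1+\frac\rho{1+\rho}\bigl(\sqrt{1+p^is_0/u}-1\bigr)\Bigr).
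\]
Once the classes of $u,v,\theta$ modulo $p$ are fixed, $\theta$ and $\Psi$ are power series in $u-u_0$ and $v-v_0$ with coefficients in $\Z_p$. Since $p$ is odd, we have coefficientwise
\[
\Psi\equiv h\psi\pmod p,\qquad\psi=\frac\theta{(1+\rho)u},\qquad h=-Bs_0\in\Z_p^\times.
\]
From $\theta_u=\theta(1-\rho^2)/(2u)$ and $\theta_v=-\theta^3/(2u)$ we get
\begin{equation}\label{der}
\psi_u=-\frac\theta{2u^2},\qquad\psi_v=-\frac{\theta^3}{2(1+\rho)^2u^2},\qquad\psi_{uv}=\frac{\theta^3}{4u^3}.
\end{equation}
Note also that $v=u(1-\rho^2)/\theta^2$.

\emph{Suppose that $j\ge2$.} We claim that the columns $v_1$ and $v_2$ are orthogonal unless $v_1\equiv v_2\pmod{p^{j-1}}$. In their inner product, fix the classes of $u,\theta_1,\theta_2$ modulo $p$, and consider the phase $\Psi(u,v_1)-\Psi(u,v_2)$ as a series in $u$. If $\theta_1\not\equiv\theta_2$, its linear coefficient is a unit, by \eqref{der}. If $\theta_1\equiv\theta_2$, then $v_1\equiv v_2\pmod p$. The phase is then $v_1-v_2$ times an integral series whose linear coefficient is congruent to the unit $h\psi_{uv}$. In both cases Lemma \ref{padic}(c) shows that the phase runs uniformly over a class modulo $p^l$ for some $l<j$.  So the sum over $u$ vanishes, and the claim follows.

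It therefore suffices to treat the columns $v+p^{j-1}t$ with $t\bmod p$. For coefficients $z_t$ put $\widehat z(\xi)=\sum_tz_te_p(t\xi)$. Taylor expansion gives
\[
\sum_u\Bigl|\sum_tz_t\mathcal W(u,v+p^{j-1}t)\Bigr|^2\le2\sum_{u,\theta}|\widehat z(h\psi_v)|^2.
\]
By \eqref{der} we have $(1-p^\nu\theta)^2=-2\psi_vv^2\theta$. So a given value of $\psi_v$ modulo $p$ allows at most two classes of $\theta$ modulo $p$, and for each of them at most two classes of $u$. By Parseval's identity the right side is at most $8p^j\|z\|^2$, as required.

\emph{Suppose that $j=1$.} The trivial bound suffices if $\nu\ge1$, so let $\nu=0$ and work in $\F_p$. The column $v=0$ has norm $O(p^{1/2})$. For $v\ne0$, put $X=1/u$, $Z=1/v$ and $t=1/\theta$. Then $X=Z(t^2-1)$ and $\psi=Z(t-1)$. Restoring the missing term $t=0$ changes the norm by at most $1$. After removing the factor $e_p(-hZ)$ from each column and adding the row $X=0$, we are left with the matrix
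\[
\mathcal W'(X,Z)=\sum_{t:\ Z(t^2-1)=X}e_p(htZ).
\]
Its Fourier transform $\sum_X\mathcal W'(X,Z)e_p(\xi X)$ vanishes at $\xi=0$. For $\xi\ne0$ it equals
\[
\mathfrak g_p\Bigl(\frac{\xi Z}p\Bigr)e_p\Bigl(-Z\Bigl(\xi+\frac{h^2}{4\xi}\Bigr)\Bigr),
\]
where $\mathfrak g_p$ is the quadratic Gauss sum. The map $\xi\mapsto\xi+h^2/(4\xi)$ is at most two-to-one, so two applications of Parseval's identity give $\|\mathcal W'\|^2\le2p$.
\end{proof}

\subsection{Applying Cauchy's inequality}

\begin{lemma}\label{trilinear}
The sum \eqref{tri} satisfies
\[
|\mathcal T|^2\ll q^{1+\eps}\|\alpha_1\|^2\|\alpha_2\|^2\Bigl(q_1NM^2+N^3M^2\,\frac{q_2+M}{q_2^{1/2}}\Bigr).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{local} at each $p\mid q$, with $y=k/n\in\Z_p$. The product of the absolute constants is $O(q^\eps)$. Cauchy's inequality in $m$ and $\sigma=(\sigma_p)_{p\mid q}$ gives $|\mathcal T|^2\le q\|\alpha_2\|^2\mathcal U$, where
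\[
\mathcal U=\sum_{m\in\Z}\sum_\sigma\Bigl|\sum_n\alpha_1(n)\sum_{k+k'=nm}\beta(k)\gamma(k')\prod_{p\mid q}H_{\sigma_p}(k/n,m)\Bigr|^2.
\]
Open the square, and put $y=k_1/n_1$, $y'=k_1'/n_1$ and $s=k_2/n_2-k_1/n_1$. With $\beta$ and $\gamma$ taken to vanish off $\Z$, we find that $\mathcal U=\sum_{n_1,n_2}\alpha_1(n_1)\overline{\alpha_1(n_2)}\sum_s\mathcal B_s$, where
\[
\mathcal B_s=\sum_{y+y'\in\Z}\beta(n_1y)\overline{\beta(n_2(y+s))}\;\gamma(n_1y')\overline{\gamma(n_2(y'-s))}\prod_{p\mid q}\mathcal K_{p,s}(y,y').
\]
Let $g=(n_1,n_2)$. By \eqref{supp} we have $y,y',s\ll M$. Hence $s=gh/(n_1n_2)$ with $h\in\Z$ and $h\ll MN^2/g$. For a given $s$, the variable $y$ lies in a single coset of $g^{-1}\Z$.

\emph{The diagonal $s=0$.} Here $gy$ and $gy'$ are non-zero integers of size $O(gM)$ whose sum is divisible by $g$. They are divisible by $D^2$ and $E^2$ respectively. The number of pairs is therefore
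\[
\ll gM^2\min(D^{-2},E^{-2})\le\frac{gM^2}{DE}.
\]
Lemma \ref{local}(i) gives $\mathcal B_0\ll q^\eps q_1gM^2$. Since
\[
\sum_{n_1,n_2}|\alpha_1(n_1)\alpha_1(n_2)|\,(n_1,n_2)\ll N^{1+\eps}\|\alpha_1\|^2,
\]
this yields the first term of the lemma.

\emph{The off-diagonal $s\ne0$.} Split the range of $y$ into $g$ cosets $y_0+\Z$. On each of them $y'\in-y_0+\Z$, and $\mathcal B_s$ becomes a bilinear form in two vectors of norm $\ll q^\eps M^{1/2}$, supported on intervals of length $O(M)$. By Lemma \ref{local}(ii), the kernel has a period of at least $q_2$ in each variable. Over full periods it is the tensor product of the local matrices, so it has norm $\ll q^\eps q_2^{1/2}(h,q^2)$. Each interval is covered by $O(1+M/q_2)$ periods. It follows that
\[
\mathcal B_s\ll q^\eps gM(1+M/q_2)\,q_2^{1/2}(h,q^2).
\]
Now $\sum_{0<|h|\ll MN^2/g}(h,q^2)\ll q^\eps MN^2/g$ and $(\sum_n|\alpha_1(n)|)^2\ll N\|\alpha_1\|^2$. This yields the second term.
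\end{proof}

\subsection{Choice of parameters}
Insert \eqref{norms} into Lemma \ref{trilinear}. The resulting bound increases with $N$ and $M$, so we may take $N=L_1^2$ and $M=L_2^2$. Together with \eqref{bessel} and \eqref{degen}, this gives
\[
|S(Y)|^2\ll q^\eps\left(\frac q{L_1L_2}+q^{1/2}+\frac{(qq_1)^{1/2}}{L_1}+\frac{q^{1/2}L_1(q_2+L_2^2)^{1/2}}{q_2^{1/4}}\right).
\]
With $L_2\asymp q^\eps q_2^{1/2}$, the right side is
\[
\ll q^\eps\Bigl(\frac q{L_1q_2^{1/2}}+q^{1/2}q_2^{1/4}L_1\Bigr).
\]
We take $L_1\asymp q^\eps(1+q^{1/4}q_2^{-3/8})$, adjusting the constants so that the two intervals are disjoint. This proves Proposition \ref{prop}, subject to Case 3 of Lemma \ref{local}.

For $q=p^r$ and $q_1=p^{\lceil r/3\rceil}$, that case does not occur. Since $q_2\le q^{2/3}$, Lemma \ref{reduce} gives
\[
L\left(f\otimes\chi,\tfrac12\right)\ll q^{3/8+\eps}q_2^{-1/16}=q^\eps p^{(5r+\lceil r/3\rceil)/16}.
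\]
This is Theorem \ref{t1}, and Corollary \ref{c1} is the case $r=2$.

\section{Proof of Theorem \ref{t2}}\label{s5}

Let $\chi$ be a non-trivial character modulo an odd prime $p$, and write $G=G_0$ and $\mathcal C=\mathcal C_p$. In Case 3 of Lemma \ref{local} we use a single index $\sigma$, with $c_\sigma=1$ and $H_\sigma(y,m)=p^{-1/2}\mathbf 1_{p\nmid m}G(y/m)$, and we take $P=P'=p$. The bound $|G|\le2p^{1/2}$ gives (i), and also (ii) when $p\mid s$. The next proposition completes that lemma. Theorem \ref{t2} then follows from Proposition \ref{prop} and Lemma \ref{reduce}.

\begin{proposition}\label{prime}
For $s\in\F_p^\times$, the $p\times p$ matrix
\[
\mathcal K_s(y,y')=\frac{\mathbf 1_{y+y'\ne0}}p\,G\Bigl(\frac y{y+y'}\Bigr)\overline{G\Bigl(\frac{y+s}{y+y'}\Bigr)}
\]
has norm $O(p^{1/2})$.
\end{proposition}

\subsection{Applying the Fourier transform}
Put
\[
\widetilde G(y,y')=\sum_{v\ne0}\chi(1+1/v)\,\chi(y+v(y+y')).
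\]
This equals $\chi(y+y')G(y/(y+y'))$ if $y+y'\ne0$, and $-\chi(y)$ otherwise. Expanding the second character into additive characters, we get
\[
\widetilde G(y,y')=\frac1{\tau_{\bchi}}\sum_{\xi,\xi'}\chi(\xi)\bchi(\xi')\bchi(\xi-\xi')\,e_p(\xi y+\xi'y').
\]
Consider the matrix with rows $(y_1,y_2)$, columns $(y_1',y_2')$ and entries
\[
p^{-1}\,\widetilde G(y_1,y_1')\overline{\widetilde G(y_2,y_2')}\,\mathbf 1_{y_1+y_1'=y_2+y_2'}.
\]
It is block diagonal with respect to $s=y_2-y_1=y_1'-y_2'$, and its $s$-th block differs from $\mathcal K_s$ by a matrix of norm at most $1/p$. We detect the equation by additive characters $e_p(X\,\cdot)$. The entries become
\[
p^{-3}\sum_{Y,Z\in\F_p^2}\mathsf Q(Y,Z)\,e_p(Y_1y_1-Y_2y_2)\,e_p(Z_1y_1'-Z_2y_2'),
\]
where
\[
\mathsf Q(Y,Z)=\mathsf R(Y,Z)\sum_{X\in\F_p}\chi(Y_1-X)\bchi(Y_2-X)\bchi(Z_1-X)\chi(Z_2-X)
\]
and $\mathsf R(Y,Z)=\bchi(Y_1-Z_1)\chi(Y_2-Z_2)$. Subtracting $\mathsf Q_0=(p-2)\mathbf 1_{Y_1=Y_2}\mathbf 1_{Z_1=Z_2}$ from $\mathsf Q$ affects only the block $s=0$. The Fourier matrix on $\F_p^2$ is $p$ times a unitary matrix, so it suffices to prove
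\begin{equation}\label{goal}
\|\mathsf Q-\mathsf Q_0\|\ll p^{3/2}.
\end{equation}

The submatrix of $\mathsf Q-\mathsf Q_0$ with $Y_1=Y_2$ and $Z_1=Z_2$ is $-(p-2)$ times the identity. Where exactly one of these equalities holds, there are $O(p^3)$ entries, each of absolute value at most $2$. These parts satisfy \eqref{goal}.

Now let $Y_1\ne Y_2$ and $Z_1\ne Z_2$. Define a function on $\mathsf G=PGL(2,\F_p)$ by
\[
\mathcal Q\sm abcd=\chi(c)\bchi(b)\,\mathcal C(a,b,c,d).
\]
With $g_Y=\sm1{-Y_1}1{-Y_2}$, we have $g_Yg_Z^{-1}=\sm{Y_1-Z_2}{Z_1-Y_1}{Y_2-Z_2}{Z_1-Y_2}$ in $\mathsf G$. Add the point $X=\infty$ to the sum and substitute $u=g_ZX$. This gives
\[
\mathsf Q(Y,Z)=\chi(-1)\mathcal Q(g_Yg_Z^{-1})-\mathsf R(Y,Z).
\]
The matrix $\mathsf R$ is a tensor product of two convolution operators of norm $p^{1/2}$, so it has norm $p$.

Let $\mathbf d(t)=\operatorname{diag}(t,1)$. The elements $\mathbf d(t)g_Y$ are distinct, and
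\[
\mathcal Q(\mathbf d(t)\,g\,\mathbf d(t')^{-1})=\bchi(t')^2\mathcal Q(g).
\]
So the norm of $(\mathcal Q(g_Yg_Z^{-1}))_{Y,Z}$ is at most $1/(p-1)$ times the norm of convolution by $\mathcal Q$ on $\ell^2(\mathsf G)$. Thus \eqref{goal} follows from the next lemma.

\subsection{Evaluation in irreducible representations}

\begin{lemma}
For every irreducible unitary representation $\pi$ of $\mathsf G$,
\[
\Bigl\|\sum_{g\in\mathsf G}\mathcal Q(g)\pi(g)\Bigr\|\ll p^{5/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{eval}, the sum of $|\mathcal Q(g)|$ over the elements with $d=0$ is $O(p^{5/2})$. Every other element is uniquely of the form $g=\sm{\ell+bc}bc1$ with $\ell\ne0$. Put $w_\ell=\sm0\ell10$, so that $gw_1=\mathbf n(b)w_\ell\mathbf n(c)$. Let $\Pi_\xi$ be the orthogonal projection onto the subspace on which $\mathbf n(x)$ acts by $e_p(\xi x)$. We have to bound
\begin{equation}\label{blocks}
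\sum_{d\ne0}\mathcal Q(g)\pi(gw_1)=\sum_{\ell\ne0}\sum_{\xi,\xi'}\widehat{\mathcal Q}(\xi,\xi';\ell)\,\Pi_\xi\,\pi(w_\ell)\,\Pi_{\xi'},
\end{equation}
where $\widehat{\mathcal Q}(\xi,\xi';\ell)=\sum_{b,c}\mathcal Q(g)e_p(\xi b+\xi'c)$. For $x\ne0$ we have
\[
G(x)=\chi(x)\sum_{vv'=1/x}\chi(1+v)\chi(1+v').
\]
Lemma \ref{eval}(i) therefore gives
\[
\widehat{\mathcal Q}(\xi,\xi';\ell)=\chi(-1)\sum_{bcvv'=-\ell}\chi^2(c)\chi(1+v)\chi(1+v')\,e_p(\xi b+\xi'c).
\]

If $\xi=0$, eliminating $b$ shows that $|\widehat{\mathcal Q}|\le p$. If $\xi'=0\ne\xi$, eliminating $c$ leaves a Gauss sum times the square of a Jacobi sum, so $|\widehat{\mathcal Q}|\le p^{3/2}$. Since the projections are mutually orthogonal, the terms of \eqref{blocks} with $\xi\xi'=0$ have total norm $O(p^{3/2})$ for each $\ell$. This is admissible, and it finishes the proof if $\dim\pi=1$.

If $\dim\pi>1$, then $\Pi_\xi$ has rank one for $\xi\ne0$. Choose a unit vector $\mathbf v_1$ in the image of $\Pi_1$. Then $\mathbf v_\xi=\pi(\mathbf d(\xi))^{-1}\mathbf v_1$ spans the image of $\Pi_\xi$. Put $J(t)=\langle\pi(w_t)\mathbf v_1,\mathbf v_1\rangle$. For $\xi\xi'\ne0$ we have
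\[
\langle\pi(w_\ell)\mathbf v_{\xi'},\mathbf v_\xi\rangle=J(\xi\xi'\ell),\qquad
\widehat{\mathcal Q}(\xi,\xi';\ell)=\bchi(\xi')^2\,\widehat{\mathcal Q}(1,1;\xi\xi'\ell).
\]
So the rest of \eqref{blocks} has norm at most
\begin{equation}\label{last}
p\,\Bigl|\sum_{t\ne0}\widehat{\mathcal Q}(1,1;t)J(t)\Bigr|.
\end{equation}
Expanding $\chi(1+v)$ and $\chi(1+v')$ into additive characters gives
\[
\widehat{\mathcal Q}(1,1;t)=\chi(-1)\,\tau_{\bchi}^{-2}\,\mathrm{Hyp}(-t).
\]
On the other hand, $J(t)=p^{-1}\sum_xe_p(-x)\operatorname{tr}\pi(w_t\mathbf n(x))$, and $w_t\mathbf n(x)$ is a non-scalar matrix of trace $x$ and determinant $-t$. By the character table of $GL(2,\F_p)$ (see \cite{PS}), there are $\mathbb E$ and $\vartheta$ as in Lemma \ref{katz} and a fixed sign such that
\[
\operatorname{tr}\pi(w_t\mathbf n(x))=\pm\sum_{\operatorname{Tr}z=x,\ \mathrm Nz=-t}\vartheta(z).
\]
For a twist of the Steinberg representation there is an extra term, which is independent of $x$ and so drops out. Hence $J(t)=\pm p^{-1}\mathrm{Kl}(-t)$. By Lemma \ref{katz}, the quantity \eqref{last} is $\ll p\cdot p^{-2}\cdot p^{7/2}=p^{5/2}$.
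\end{proof}

This proves Proposition \ref{prime}, and with it Theorem \ref{t2}.

\subsection{Proof of Corollary \ref{c2}}
Both terms in Theorem \ref{t2} are at most $q^{11/32}$ when $q^{1/4}\le q_1\le q^{1/2}$. So we need a divisor $q_1$ in this range that is a multiple of $q_0=\prod_{p^2\mid q}p$. If $q_0\ge q^{1/4}$, take $q_1=q_0$.

Otherwise write $q=q'q''$, where the prime factors of $q'$ are less than $q^{1/4}$ and those of $q''$ are at least $q^{1/4}$. Then $q_0^2\mid q'$. If $q'\ge q^{1/4}$, multiply $q_0$ by the prime factors of $q'/q_0$, one at a time, until the product first reaches $q^{1/4}$. The result is less than $q^{1/2}$. If $q'<q^{1/4}$, then $q''>q^{3/4}$, so $q''$ is composite. Its least prime factor $p$ satisfies $q^{1/4}\le p\le(q'')^{1/2}$, and we take $q_1=q_0p$.\qed

\end{document}
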